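\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Krat}{\mathcal{K}_{rat}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
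\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Multiple ergodic averages for any number of polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every family of $k$ essentially distinct integer polynomials we determine the least $s$ such that the Host--Kra factor $\cZ_s$ is always characteristic for the associated multiple ergodic averages. It is the largest degree of a polynomial identity satisfied by several independent copies of the progression. We deduce that $\cZ_{k-1}$ is characteristic for all $k\geq2$, as conjectured by Frantzikinakis. The companion conjecture, that $s$ is determined by Weyl systems, is false: it fails for
$$\{n,\ 2n,\ 3n,\ 4n,\ n^3-n^2,\ n^3,\ n^3+n^2-n\}.$$
We show that $s$ is at most twice the value predicted by Weyl systems, and that the constant $2$ is best possible.
\end{abstract}

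\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{Background}
Throughout, $(X,\mathcal X,\mu,T)$ is an invertible measure preserving system and $P=\{p_1,\ldots,p_k\}$ is a family of polynomials with integer coefficients. We put $p_0=0$ and always assume that the polynomials are \emph{essentially distinct}, that is, $p_i-p_j$ is nonconstant for $0\leq i<j\leq k$. The polynomial Szemer\'edi theorem of Bergelson and Leibman~\cite{BL} led to the study of the averages
\begin{equation}\tag{$P$}
\frac1{N-M}\sum_{n=M}^{N-1}T^{p_1(n)}f_1\cdot\ldots\cdot T^{p_k(n)}f_k,
\qquad f_1,\ldots,f_k\in L^\infty(\mu).
\end{equation}
A factor $\mathcal C$ is \emph{characteristic at $i$} if these averages tend to $0$ in $L^2(\mu)$, as $N-M\to\infty$, whenever $\E(f_i|\mathcal C)=0$. It is \emph{characteristic} if this holds for $i=1,\ldots,k$. The basic result involves the factors $\cZ_0\subset\cZ_1\subset\cdots$ of Host and Kra~\cite{HK1}; see also Ziegler~\cite{Z}.

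\begin{theorem}[{\bf Host \& Kra~\cite{HK1,HK2}, Leibman~\cite{L3}}]\label{T:HKL}
The averages $(P)$ converge in $L^2(\mu)$, and there is an $s=s(P)$ such that $\cZ_s$ is characteristic in every ergodic system. In an ergodic system, each $\cZ_s$ is an inverse limit of $s$-step nilsystems.
\end{theorem}

The proof does not give the best value of $s$. Frantzikinakis~\cite{F1} found the smallest characteristic factor when $k\leq3$ and when $P=\{l_1p,\ldots,l_kp\}$, and proposed two statements for general families:
\begin{itemize}
\item[(C1)] If $k\geq 2$, then $\cZ_{k-1}$ is characteristic.
\item[(C2)] The best value of $s$ is $W(P)-1$.
\end{itemize}
Here $W(P)$ is the Weyl complexity of Bergelson, Leibman, and Lesigne~\cite{BLL}. By \cite[Proposition~3.3]{F1}, $W(P)-1$ is the least $s$ that works for all connected \emph{Weyl systems}, that is, for all ergodic unipotent affine transformations of tori.

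Both statements are known for linearly independent polynomials~\cite{FK}. Leibman~\cite{L4} described the relevant orbit closures for several classes of nilsystems and gave upper bounds for $s$. The most general earlier result is due to Kuca~\cite{K1}. He proved (C1) and (C2), for totally ergodic systems, when all identities $\sum_iQ_i(x+p_i(y))=0$ are sums of homogeneous ones. This hypothesis fails already for $\{n,2n,n^2\}$. For commuting transformations, Liu~\cite{Li} recently obtained a reduction to polynomial phases under a rank condition on $P$. The general problem is recorded as open in \cite{F2}, \cite{K1}, and \cite[Problem~33]{K2}. To our knowledge, (C1) was open for each $k\geq4$, and for general $k$ it was open even for Weyl systems.

In this paper we prove (C1), disprove (C2), and find the correct value of $s$.

\subsection{Results on characteristic factors}
We begin with the bound.

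\begin{theoremA}
Let $P$ be a family of $k\geq2$ essentially distinct integer polynomials. Then in every ergodic system the factor $\cZ_{k-1}$ is characteristic for the averages $(P)$.
\end{theoremA}

The family $\{n,2n,\ldots,kn\}$ shows that $k-1$ cannot be lowered. To give the exact answer for an individual family we need a definition.

\begin{definition}
An \emph{$r$-fold relation} of $P$ is a tuple $(Q_0,\ldots,Q_k)$ of polynomials in $\Q[u_1,\ldots,u_r]$ such that
\begin{equation}\label{E:rel}
\sum_{j=0}^kQ_j\big(x_1+p_j(y_1),\ldots,x_r+p_j(y_r)\big)=0
\end{equation}
identically in $x_1,y_1,\ldots,x_r,y_r$. Let $c_i(P)$ be the supremum of the total degree of $Q_i$ over all $r\geq 1$ and all $r$-fold relations. Let $w_i(P)$ be the same supremum over $1$-fold relations. Put $c(P)=\max_ic_i(P)$ and $w(P)=\max_iw_i(P)$.
\end{definition}

The forms of highest degree in a relation add up to zero, so both maxima are attained at some $i\geq1$. The number $w_i(P)$ is Kuca's algebraic complexity, and he proved in \cite{K1} that $W(P)=w(P)+1$. For general systems one has to allow $r>1$.

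\begin{theoremB}
Let $P$ be a family of $k$ essentially distinct integer polynomials, let $1\leq i\leq k$, and let $s=c_i(P)$.

\noindent $(i)$ If $s\geq1$, then $\cZ_s$ is characteristic at $i$ in every ergodic system. If $s=0$, the same holds for the rational Kronecker factor $\Krat$.

\noindent $(ii)$ If $s\geq1$, there is a totally ergodic nilsystem in which $\cZ_{s-1}$ is not characteristic at~$i$.
\end{theoremB}

We will see that all relations have degree at most $k-1$, and that only $r=1$ and those $r$ with $r(r+1)/2\leq k-1$ are needed. So $c_i(P)$ can be computed by finite dimensional linear algebra. Note that Theorem~B concerns the scale of Host--Kra factors. We do not describe intermediate factors, such as the affine factor that appears in \cite{F1} for $\{n,2n,n^2\}$.

\subsection{Results on Weyl complexity}
By Theorem~B, statement (C2) amounts to the equality $c(P)=w(P)$.

\begin{theoremC}
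$(i)$ If $w_i(P)\leq2$, or if $k\leq4$, then $c_i(P)=w_i(P)$. Whenever $w_i(P)\geq1$ we have $w_i(P)\leq c_i(P)<2w_i(P)$.

\noindent $(ii)$ The family $P=\{n,2n,3n,4n,n^3-n^2,n^3,n^3+n^2-n\}$ has $w(P)=3$ and $c(P)=4$.
\end{theoremC}

For this family, $\cZ_3$ is characteristic in all connected Weyl systems but not in all totally ergodic nilsystems. So (C2) is false. We do not decide here whether it can fail for $k=5$ or $6$. Our last result shows that the failure can be as large as Theorem~C allows.

\begin{theoremD}
For every $\varepsilon>0$ there are families $P$, with $c(P)$ arbitrarily large, such that $c(P)\geq(2-\varepsilon)w(P)$.
\end{theoremD}

Let us outline the proofs. In Section~\ref{S:rel} we show that $c(P)\leq k-1$. The main step bounds the order of vanishing at $t=0$ of a sum $\sum_ib_i(t)e^{tp_i(y)}$, by an induction in which the $p_i$ are grouped according to their leading terms.

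In Section~\ref{S:cf} we prove Theorem~B. As in \cite{F1,L4,K1}, the problem is to show that the group $H$ attached to a certain polynomial orbit on a nilmanifold is large, and we do so by taking commutators. The difficulty is that the polynomial sequence lies in $H$ only modulo the lattice. We remove the lattice element by dividing the sequence by its Galois conjugates. This produces explicit elements of $H$, and any linear functional that kills their $r$-fold brackets gives an $r$-fold relation. Conversely, every relation can be realized by a nilsystem.

Theorems~C and~D are then purely algebraic. They are proved in Sections~\ref{S:weyl} and~\ref{S:sharp}.

\medskip
{\bf Notation:} We write $Tf=f\circ T$ and $[r]=\{1,\ldots,r\}$. The \emph{top form} of a polynomial is its homogeneous part of highest degree.

\section{Background in ergodic theory and nilsystems}

\subsection{Ergodic theory background}
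We refer to \cite{HK3} for the factors $\cZ_s$ and for nilsystems. The factor $\Krat$ is generated by the functions invariant under some power of $T$, and it is contained in $\cZ_1$. If $Y$ is a factor of $X$, then $\cZ_s(Y)\subset\cZ_s(X)$. For $s,q\geq1$ we have $\cZ_s(T^q)=\cZ_s(T)$.

An ergodic nilsystem is totally ergodic if and only if it is connected. For any ergodic nilsystem there is a $q$ such that $T^q$ has finitely many ergodic components, each of them a totally ergodic nilsystem \cite[Proposition~2.1]{F1}.

\subsection{Nilsystems in standard form}
Let $U$ be a connected, simply connected nilpotent Lie group with Lie algebra $\fu$ and lattice $\Gamma$. The $\Q$-span of $\log\Gamma$ is a rational structure on $\fu$. A connected subgroup $H$ has a closed orbit $H\Gamma/\Gamma$ if and only if its Lie algebra is rational; we then call $H$ \emph{rational}.

Let $D$ be a nilpotent derivation of $\fu$ such that the automorphism $e^D$ preserves $\Gamma$. Then $\fg=\fu\rtimes\R D$ is a nilpotent Lie algebra, with a rational structure in which $D$ is rational. For $A\in D+\fu$ define, computing in the group $\exp\fg$,
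$$X=U/\Gamma,\qquad T(x\Gamma)=e^Axe^{-D}\Gamma .$$
With the Haar measure, this is the nilsystem given by translation by $e^A$ on $(U\rtimes\Z)/(\Gamma\rtimes\Z)$. We say that it is in \emph{standard form}.

Every connected nilsystem has such a form. Indeed, write the translating element as $b\gamma$, with $b$ in the identity component and $\gamma$ in the lattice. Take for $U$ the universal cover of the identity component, and for $e^D$ the conjugation by $\gamma$.

Put $\fu_1=\fu$, $\fu_{j+1}=[\fg,\fu_j]$, and $U_j=\exp\fu_j$. For $j\geq2$ the $U_j$ are the terms of the lower central series of $U\rtimes\Z$. In this notation, the ergodicity criterion for nilsystems \cite{Pa,L1} and the description of their Host--Kra factors (\cite{Z}, \cite[Theorem~2.2]{F1}) read as follows.

\begin{proposition}\label{P:nil}
A nilsystem in standard form is ergodic if and only if no nonzero rational linear functional on $\fg$ vanishes both on $[\fg,\fg]$ and at $A$. In that case it is uniquely ergodic and totally ergodic, and for $s\geq0$ the factor $\cZ_s$ consists of the $U_{s+1}$-invariant sets.
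\end{proposition}

\subsection{Polynomial sequences on nilmanifolds}

\begin{theorem}[{\bf Leibman~\cite{L2}}]\label{T:L}
Let $G/\Lambda$ be a nilmanifold and let $g({\bf n})=a_1^{q_1({\bf n})}\cdots a_l^{q_l({\bf n})}$, where $a_j\in G$ and the $q_j$ are integer polynomials on $\Z^2$. There are a connected closed subgroup $H$ of $G$ and a finite index subgroup $\Omega$ of $\Z^2$ with the following property. As ${\bf n}$ runs over any coset of $\Omega$, the points $g({\bf n})\Lambda$ lie in a closed $H$-orbit, and they are uniformly distributed in it along every F{\o}lner sequence.
\end{theorem}

For a nilsystem in standard form and a family $P$ with all $p_j(0)=0$, put
$$g(u)=e^{uA}e^{-uD}\in U,\qquad \bar g(x,y)=\big(g(x+p_j(y))\big)_{0\leq j\leq k},\qquad\bar\Gamma=\Gamma^{k+1}.$$

\begin{lemma}\label{L:limit}
Suppose that the nilsystem is ergodic. There is a probability measure $\mu_P$, supported on the closure of $\{\bar g(m,n)\bar\Gamma\colon m,n\in\Z\}$ in $X^{k+1}$ and with all marginals equal to $\mu$, such that for $f_0,\ldots,f_k\in L^\infty(\mu)$
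\begin{equation}\label{E:limit}
\lim_{N-M\to\infty}\frac1{N-M}\sum_{n=M}^{N-1}\int\prod_{j=0}^kT^{p_j(n)}f_j\,d\mu=\int f_0\otimes\cdots\otimes f_k\,d\mu_P .
\end{equation}
Moreover, $\mu_P$ is invariant under a connected rational subgroup $H$ of $U^{k+1}$ such that $\bar g(m,n)\in H\bar\Gamma$ for all $(m,n)$ in a finite index subgroup $\Omega$ of $\Z^2$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{T:L} to the sequence $(e^{(m+p_j(n))A})_j$ in $(U\rtimes\Z)^{k+1}$. Let $\mu_P$ be the average, over the cosets of $\Omega$, of the Haar measures of the corresponding $H$-orbits. Since $\bar g(0,0)$ is the identity, the orbit corresponding to $\Omega$ is $H\bar\Gamma/\bar\Gamma$. This gives the last assertion.

Let the $f_j$ be continuous. By unique ergodicity, the integral on the left of \eqref{E:limit} is the limit of the averages of $\prod_jf_j(g(m+p_j(n))\Gamma)$ over $0\leq m<K$. Using boxes $[0,K)\times[M,N)$, with $K$ large in terms of $M$ and $N$, we get \eqref{E:limit}. It follows that the marginals are $\mu$, and \eqref{E:limit} extends to bounded functions by approximation.
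\end{proof}

\section{Relations for families of $k$ polynomials}\label{S:rel}

\subsection{Basic properties}
The numbers $c_i$ and $w_i$ do not change if we add constants to the $p_j$, multiply all of them by a nonzero rational, make an invertible affine change of variable, or subtract one polynomial from all of $p_0,\ldots,p_k$. In particular we can assume that $p_j(0)=0$, and we do so in this section. Allowing complex coefficients in the $Q_j$ changes nothing, as one sees by expanding them in a basis of $\C$ over $\Q$.

A relation remains a relation if we apply $\partial/\partial u_l$ to all the $Q_j$. The same is true if we substitute $u_l=h$ or $u_l=u_{l'}+h$ with $h\in\Q$: take $(x_l,y_l)=(h,0)$ or $(x_l,y_l)=(x_{l'}+h,y_{l'})$ in \eqref{E:rel}.

\subsection{The degree bound}

\begin{lemma}\label{L:order}
Let $p_0,\ldots,p_k\in\C[y]$ be distinct polynomials with zero constant term. Let $b_0,\ldots,b_k\in\C[[t]]$ be not all zero, and let $o=\min_i\ord b_i$. Then the series
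$$f=\sum_{i=0}^kb_i(t)e^{tp_i(y)}\in\C[y][[t]]$$
satisfies $\ord_tf\leq o+k$.
\end{lemma}

\begin{proof}
We can assume that all $b_i$ are nonzero and, after multiplying by $e^{-tp_0}$, that $p_0=0$. Let $d=\max_i\deg p_i$, with $d=0$ if $k=0$. Define the \emph{$\rho$-weight} of $t^my^e$ to be $\rho m-e$. Every monomial of $f$ has nonnegative $d$-weight. We prove the following by induction on $k$.

\smallskip
\noindent{\bf Claim.} \emph{We have $f\neq0$, and there is an $E\in[0,kd]$ such that for every $\rho>d$ the monomials of $f$ of least $\rho$-weight have $\rho$-weight at most $\rho(o+k)-E$ and $y$-degree at most $E$.}
\smallskip

Such a monomial has $t$-degree at most $o+k$, so the Claim implies the lemma. For $k=0$ take $E=0$.

Let $k\geq1$, so that $d\geq1$. Split the polynomials into classes $C_1,\ldots,C_h$ according to the coefficient of $y^d$, and call these coefficients $a_1,\ldots,a_h$. Since $p_0=0$, we have $h\geq2$. Write $|C_j|=k_j+1$ and pick $q_j\in C_j$. Then
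$$f=\sum_{j=1}^he^{tq_j}f_j,\qquad f_j=\sum_{p_i\in C_j}b_ie^{t(p_i-q_j)}.$$
The exponents in $f_j$ have degree less than $d$, so the Claim applies to $f_j$ with $\rho=d$. Denote its data by $o_j$ and $E_j\leq k_jd$, and let $v_j$ be the least $d$-weight of a monomial of $f_j$. Put
$$E=\sum_jE_j+(h-1)d,\qquad v=\min_jv_j,\qquad J=\{j\colon v_j=v\}.$$
Since $k=\sum_jk_j+h-1$, the number $kd-E=\sum_j(k_jd-E_j)$ is a sum of nonnegative terms. Choosing $j$ with $o_j=o$, we get
\begin{equation}\label{E:v}
v\leq d(o+k_j)-E_j\leq d(o+k)-E.
\end{equation}

Let $z=ty^d$. The monomials of $d$-weight $v$ are $t^{m_0}y^{e_0}z^l$, $l\geq0$, for some $m_0\geq0$ and $0\leq e_0<d$. For $j\in J$, the part of $f_j$ of $d$-weight $v$ is $t^{m_0}y^{e_0}g_j(z)$, where $g_j$ is a nonzero polynomial with $e_0+d\deg g_j\leq E_j$. The series $e^{tq_j}$ equals $e^{a_jz}$ plus terms of positive $d$-weight. So $f$ has no terms of $d$-weight below $v$, and its part of $d$-weight $v$ is
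$$t^{m_0}y^{e_0}\sum_{j\in J}g_j(z)e^{a_jz}.$$
The last sum is nonzero because the $a_j$ are distinct. It solves a linear differential equation with constant coefficients of order $\sum_{j\in J}(\deg g_j+1)$, so it vanishes at $z=0$ to a smaller order. Hence $f$ contains a monomial $t^my^e$ of least $d$-weight $v$ with
$$e\leq e_0+\sum_{j\in J}(E_j-e_0)+(|J|-1)d\leq E.$$
By \eqref{E:v}, $m\leq o+k$. For $\rho>d$ it follows that $\rho m-e=v+(\rho-d)m\leq\rho(o+k)-E$.

Finally, let $t^{m'}y^{e'}$ be a monomial of $f$ of least $\rho$-weight. Then $\rho m'-e'\leq\rho m-e$ and $dm'-e'\geq dm-e$. These inequalities give $m'\leq m$, and then $e'\leq e\leq E$. This proves the Claim.
\end{proof}

\begin{proposition}\label{P:bound}
Every family $P$ of $k$ essentially distinct polynomials has $c(P)\leq k-1$.
\end{proposition}

\begin{proof}
Consider first a $1$-fold relation with $\max_j\deg Q_j=d\geq0$, and put
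$$b_j(t)=\sum_{l=0}^dQ_j^{(l)}(0)\,t^{d-l},\qquad f=\sum_jb_j(t)e^{tp_j(y)}.$$
The coefficient of $t^d$ in $b_j(t)e^{tu}$ is $Q_j(u)$. So the relation says that the coefficient of $t^d$ in $e^{tx}f$ is zero for all $x$, which means that $\ord_tf\geq d+1$. Some $b_j(0)$ is nonzero, so Lemma~\ref{L:order} gives $d\leq k-1$.

For $r$-fold relations we use a partition argument, modeled on the Cauchy--Schwarz complexity of Green and Tao~\cite{GT}. Fix $i$, a set $S\subset\{0,\ldots,k\}\setminus\{i\}$, and an integer $a\geq|S|$. Apply the first part to the polynomials indexed by $S\cup\{i\}$. It shows that
$$\sum_{j\in S\cup\{i\}}R_j(x+p_j(y))\longmapsto R_i^{(a)}(0),\qquad R_j\in\Q[u],$$
is a well defined linear functional. (This is trivial if $S$ is empty.) Extend it to a functional $L_{S,a}$ on $\Q[x,y]$.

Suppose now that $a_1+\cdots+a_r\geq k$. Partition $\{0,\ldots,k\}\setminus\{i\}$ into possibly empty sets $S_1,\ldots,S_r$ with $|S_l|\leq a_l$, and apply $L_{S_1,a_1}\otimes\cdots\otimes L_{S_r,a_r}$ to \eqref{E:rel}. All terms with $j\neq i$ are killed, and we are left with $\partial_1^{a_1}\cdots\partial_r^{a_r}Q_i(0)=0$. Hence $\deg Q_i\leq k-1$.
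\end{proof}

\begin{lemma}\label{L:minimal}
Suppose that $d=c_i(P)\geq1$, and take an $r$-fold relation with $\deg Q_i=d$ and $r$ minimal. Then the top form of $Q_i$ is divisible by
$$V_r=u_1\cdots u_r\prod_{l<l'}(u_l-u_{l'}).$$
In particular $r(r+1)/2\leq d$.
\end{lemma}

\begin{proof}
This is clear for $r=1$. If $r\geq2$ and one of the linear factors does not divide the top form, then setting that factor equal to zero gives an $(r-1)$-fold relation of degree $d$ at $i$.
\end{proof}

\section{Characteristic factors for families of $k$ polynomials}\label{S:cf}
In this section we prove Theorem~B. Theorem~A follows from part $(i)$, Proposition~\ref{P:bound}, and the inclusion $\Krat\subset\cZ_1$.

\subsection{The upper bound}
Fix an ergodic nilsystem in standard form. We regard $\exp\fg_\C$ as the space $\fg_\C$ with the Baker--Campbell--Hausdorff product. A field automorphism $\sigma$ of $\C$ acts on $\fg_\C$ through the coordinates in a rational basis. This action is a group automorphism. It fixes $D$ and the elements of $\Gamma$, and it preserves the complexification of every rational subspace. Define
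$$\xi_\sigma(u)=\log\big(e^{uA^\sigma}e^{-uA}\big)=\sum_{b\geq1}\xi_{\sigma,b}\,u^b .$$
This is a polynomial with coefficients in $\fu_\C$, and $\xi_{\sigma,1}=A^\sigma-A$. For $j\geq1$, let $\ff_j$ be the complex span of all brackets
\begin{equation}\label{E:bracket}
[\xi_{\sigma_1,b_1},[\xi_{\sigma_2,b_2},\ldots,\xi_{\sigma_r,b_r}]\ldots],\qquad r\geq1,\quad b_1+\cdots+b_r\geq j.
\end{equation}
By the Jacobi identity, $[\ff_j,\ff_l]\subset\ff_{j+l}$.

\begin{lemma}\label{L:filtration}
For every $j\geq1$ we have $\fu_j\subset\ff_j$.
\end{lemma}

\begin{proof}
The map $\phi(u)=e^{uA^\sigma}e^{-uA}$ satisfies $e^{vA}\phi(u)e^{-vA}=\phi(v)^{-1}\phi(u+v)$. Therefore
$$e^{v\ad A}\xi_\sigma(u)=\log\big(e^{-\xi_\sigma(v)}e^{\xi_\sigma(u+v)}\big).$$
On the right, the coefficient of $v^au^b$ lies in $\ff_{a+b}$. Taking $a=1$ gives $[A,\xi_{\sigma,b}]\in\ff_{b+1}$. Since $\ad A$ is a derivation, $[A,\ff_j]\subset\ff_{j+1}$ for all $j$.

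Thus $\ff_1+\C A$ is a subalgebra of $\fg_\C$, and it contains every $A^\sigma$. The span of the $A^\sigma$ is invariant under all automorphisms of $\C$. Its reduced echelon basis is then fixed by all of them, so the span is rational. By Proposition~\ref{P:nil}, it maps onto $\fg_\C/[\fg_\C,\fg_\C]$. As $\fg$ is nilpotent, the $A^\sigma$ generate $\fg_\C$, and so $\ff_1+\C A=\fg_\C$.

Since $\ff_1\subset\fu_\C$, we conclude that $\ff_1=\fu_\C$. Also $[\fg_\C,\ff_j]\subset\ff_{j+1}$, and the lemma follows by induction.
\end{proof}

\begin{proposition}\label{P:upper}
In a totally ergodic nilsystem, $\cZ_s$ is characteristic at $i$ for $s=c_i(P)$.
\end{proposition}

\begin{proof}
We can assume that the system is in standard form and that all $p_j(0)=0$. Let $H$ and $\Omega$ be as in Lemma~\ref{L:limit}, and let $\fh$ be the Lie algebra of $H$. For $(m,n)\in\Omega$ write $\bar g(m,n)=h\gamma$ with $h\in H$ and $\gamma\in\bar\Gamma$. Since $\gamma^\sigma=\gamma$ and $H$ is rational,
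$$\bar g(m,n)^\sigma\,\bar g(m,n)^{-1}=h^\sigma h^{-1}\in\exp\fh_\C .$$
For integers $u$ we have $g(u)^\sigma g(u)^{-1}=e^{uA^\sigma}e^{-uA}$. Hence
\begin{equation}\label{E:inh}
\big(\xi_\sigma(x+p_j(y))\big)_{0\leq j\leq k}\in\fh_\C
\end{equation}
for $(x,y)\in\Omega$. The left side is a polynomial in $(x,y)$, so \eqref{E:inh} holds for all $x,y$.

Let $(\ell_0,\ldots,\ell_k)$ be a linear functional on $\fu_\C^{k+1}$ that vanishes on $\fh_\C$. Given $\sigma_1,\ldots,\sigma_r$, put
$$Q_j(u_1,\ldots,u_r)=\ell_j\big([\xi_{\sigma_1}(u_1),[\xi_{\sigma_2}(u_2),\ldots,\xi_{\sigma_r}(u_r)]\ldots]\big).$$
Brackets of elements \eqref{E:inh} lie in $\fh_\C$, so $(Q_0,\ldots,Q_k)$ is an $r$-fold relation with complex coefficients. Hence $\deg Q_i\leq s$. The coefficients of $Q_i$ are the values of $\ell_i$ on the brackets \eqref{E:bracket}. So $\ell_i$ vanishes on $\ff_{s+1}$, and by Lemma~\ref{L:filtration} on $\fu_{s+1}$.

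The functional was arbitrary, so $H$ contains the copy of $U_{s+1}$ in the $i$-th coordinate. Consequently the right side of \eqref{E:limit} is unchanged when $f_i$ is translated by an element of $U_{s+1}$. By Proposition~\ref{P:nil} and the mean ergodic theorem, $\E(f_i|\cZ_s)$ is an $L^2$-limit of convex combinations of such translates. So if $\E(f_i|\cZ_s)=0$, the averages $(P)$ tend to zero weakly. By Theorem~\ref{T:HKL} they do so in $L^2(\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem~B$(i)$]
We follow the reduction in \cite[Proposition~4.1]{F1}. By Theorem~\ref{T:HKL} and approximation, we can assume that the system is an ergodic nilsystem; the hypothesis on $f_i$ passes to its conditional expectation on any factor. Choose $q$ so that the ergodic components of $T^q$ are totally ergodic nilsystems. For $0\leq a<q$ write
$$p_j(qn+a)=p_j(a)+q\tilde p_j(n).$$
The $\tilde p_j$ form a family $\tilde P$ of integer polynomials with $c_i(\tilde P)=s$.

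On each ergodic component of $T^q$, the function $T^{p_i(a)}f_i$ is orthogonal to $\cZ_s$. For $s\geq1$ this holds because $\cZ_s(T^q)=\cZ_s(T)$, and for $s=0$ because $\E(f_i|\Krat)=0$. Proposition~\ref{P:upper}, applied to $\tilde P$ on each component, shows that the averages along $q\Z+a$ tend to zero. Summing over $a$ completes the proof.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem~B$(ii)$]
Assume that all $p_j(0)=0$, and take an $r$-fold relation as in Lemma~\ref{L:minimal}. For $l=1,\ldots,r$ in turn, subtract from it its specialization at $u_l=0$. We obtain a relation in which every $Q_j$ is divisible by $u_1\cdots u_r$, and still $\deg Q_i=s$.

\emph{The system.} Take letters $X_{l,b}$ with $l\in[r]$ and $b\in[k]$. Let $\fu$ be the real associative algebra whose basis consists of the words
$$X_{l,b_l}X_{l+1,b_{l+1}}\cdots X_{l',b_{l'}},\qquad 1\leq l\leq l'\leq r.$$
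The product of two words is their concatenation if that is again such a word, and is $0$ otherwise. Then $U=1+\fu$ is a simply connected nilpotent Lie group with Lie algebra $\fu$. Its elements with integer coefficients form a lattice $\Gamma$.

Define a derivation by $DX_{l,b}=(b+1)X_{l,b+1}$, where $X_{l,k+1}=0$. On the letters, the entries of $e^{\pm D}$ are binomial coefficients up to sign, so $e^D$ preserves $\Gamma$. Let
$$A=D+\sum_{l=1}^r\alpha_lX_{l,1},$$
where $1,\alpha_1,\ldots,\alpha_r$ are rationally independent. Every word is the nested bracket of its letters. So $\fg/[\fg,\fg]$ has the basis $D,X_{1,1},\ldots,X_{r,1}$, and the system is totally ergodic by Proposition~\ref{P:nil}.

\emph{The orbit.} Put $\theta_l(u)=\sum_{b=1}^ku^bX_{l,b}$, so that $\theta_l'(u)=e^{uD}(X_{l,1})$. Differentiating $g(u)=e^{uA}e^{-uD}$ gives
\begin{equation}\label{E:ode}
g'(u)=g(u)\sum_l\alpha_l\theta_l'(u).
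\end{equation}
Let $\fh'$ be the associative subalgebra of $\fu^{k+1}$ generated by the elements
$$\eta_l(x,y)=\big(\theta_l(x+p_j(y))\big)_{0\leq j\leq k},\qquad l\in[r],\quad x,y\in\R.$$
It is rational, and it contains the partial derivatives of the $\eta_l$. By \eqref{E:ode} we have $d\bar g=\bar g\sum_l\alpha_l\,d\eta_l$, and $\bar g(0,0)=1$. So $\bar g$ takes values in the rational group $H'=1+\fh'$. Hence $\mu_P$ is supported on $H'\bar\Gamma/\bar\Gamma$.

Define a linear functional $\ell_j$ on $\fu$ as follows. It sends $X_{1,b_1}\cdots X_{r,b_r}$ to the coefficient of $u_1^{b_1}\cdots u_r^{b_r}$ in $Q_j$, and it sends shorter words to $0$. All monomials of $Q_j$ occur here, by Proposition~\ref{P:bound}. The value of $(\ell_0,\ldots,\ell_k)$ on $\eta_1(x_1,y_1)\cdots\eta_r(x_r,y_r)$ is the left side of \eqref{E:rel}. Every other nonzero product of generators involves only shorter words. Therefore $(\ell_0,\ldots,\ell_k)$ vanishes on $\fh'$.

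\emph{Conclusion.} Choose a word $Z=X_{1,b_1}\cdots X_{r,b_r}$ with $\sum_lb_l=s$ and $\ell_i(Z)\neq0$. Since $X_{l,b}\in\fu_b$, we have $Z\in\fu_s$. Let $\bar Z\in\fu^{k+1}$ have $Z$ in coordinate $i$ and $0$ elsewhere. Then $\bar Z$ is central and $\bar Z\notin\fh'$.

Suppose that $\cZ_{s-1}$ is characteristic at $i$. For $z\in U_s$ and continuous $f$, the function $f(x)-f(zx)$ is orthogonal to $\cZ_{s-1}$. By \eqref{E:limit}, $\mu_P$ is then invariant under $1+v\bar Z$ for all $v\in\R$. Applying this to a point of the support and using centrality, we get $1+v\bar Z\in H'\bar\Gamma$ for all $v$. As $\bar\Gamma$ is countable, two different values of $v$ give the same coset $H'\gamma$. This forces $\bar Z\in\fh'$, a contradiction.
\end{proof}

\section{Comparison with Weyl complexity}\label{S:weyl}

\subsection{Positive results}

\begin{proof}[Proof of Theorem~C$(i)$]
Put $w=w_i(P)$ and $d=c_i(P)$. Clearly $w\leq d$, so we can assume that $d\geq1$. Take an $r$-fold relation as in Lemma~\ref{L:minimal}, and let $F$ be the top form of $Q_i$.

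For nonempty $S\subset[r]$ and $h\in\Q^r$, the polynomials $u\mapsto Q_j(h+u{\bf 1}_S)$ form a $1$-fold relation. So $(\sum_{l\in S}\partial_l)^{w+1}$ kills $Q_i$, and hence $F$. The polynomial $F(h+u{\bf 1}_S)$ is homogeneous of degree $d$ in $(h,u)$ and has degree at most $w$ in $u$. Thus $F$ vanishes to order at least $d-w$ at ${\bf 1}_S$. It vanishes to order $d$ at the origin.

By the Schwartz--Zippel lemma with multiplicities~\cite{DKSS}, the orders of vanishing of a nonzero polynomial of degree $d$ at the points of $\{0,1\}^r$ add up to at most $2^{r-1}d$. So $d+(2^r-1)(d-w)\leq2^{r-1}d$, that is,
\begin{equation}\label{E:ratio}
d\leq(2-2^{1-r})\,w .
\end{equation}
In particular $w\geq1$ and $d<2w$.

Suppose that $w\leq2$ and $d>w$. Then $r\geq2$ and $d\leq3$. Lemma~\ref{L:minimal} gives $d=3$, $r=2$, and $F=au_1u_2(u_1-u_2)$ with $a\neq0$. Choose $R_j$ with $R_j'(u)=\partial_1Q_j(u,u)$. Differentiate \eqref{E:rel} in $x_1$, or in $y_1$, and then set $(x_1,y_1)=(x_2,y_2)$. This shows that both partial derivatives of $\sum_jR_j(x+p_j(y))$ vanish. After adjusting a constant, the $R_j$ form a $1$-fold relation with $\deg R_i=3$, a contradiction.

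Finally, if $k\leq4$ then $d\leq3$ by Proposition~\ref{P:bound}. So either $w\leq2$ or $w=d=3$.
\end{proof}

\subsection{A counterexample}

\begin{proof}[Proof of Theorem~C$(ii)$]
Let $q_1=y^3-y^2$, $q_2=y^3$, $q_3=y^3+y^2-y$, and $\rho=(1,-2,1)$. Direct expansion gives
\begin{gather}
\sum_j\rho_jq_j=-y,\qquad\sum_j\rho_jq_j^3=3y^7-6y^6+3y^4-y^3,\label{E:q1}\\
\sum_j\rho_jq_j(y_1)q_j(y_2)=-y_1y_2(y_1-y_2)^2-y_1y_2(y_1+y_2)+y_1y_2.\label{E:q2}
\end{gather}
For $Q\in\Q[u_1,u_2]$ and $l\leq4$ write
$$\delta^l[Q]=\sum_{j=0}^l(-1)^{l-j}\binom ljQ(x_1+jy_1,x_2+jy_2).$$
If $Q$ is homogeneous of degree $l$, then $\delta^l[Q]=l!\,Q(y_1,y_2)$. Also $\delta^1[u_1u_2]=x_1y_2+x_2y_1+y_1y_2$. So \eqref{E:q1} and \eqref{E:q2} give
\begin{multline*}
\sum_{j=1}^3\rho_j\big(x_1+q_j(y_1)\big)\big(x_2+q_j(y_2)\big)+\frac1{24}\delta^4[u_1u_2(u_1-u_2)^2]\\
+\frac16\delta^3[u_1u_2(u_1+u_2)]-\delta^2[u_1u_2]+\delta^1[u_1u_2]=0 .
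\end{multline*}
This is a $2$-fold relation of degree $4$, so $c(P)\geq4$.

The fourth difference of $u^3$ vanishes, so $w(P)\geq3$. Suppose that $w(P)\geq4$. After differentiating, we have a relation
$$\sum_{j=0}^4Q_j(x+jy)+B(x,y)=0,\qquad B(x,y)=\sum_{j=1}^3R_j(x+q_j(y)),$$
in which the largest degree of the $Q_j$ and $R_j$ is exactly $4$. Then $B$ has total degree at most $4$. Comparing the coefficients of $y^6$ and $y^5$, we see that
\begin{equation}\label{E:rho}
\deg\sum_ja_jq_j^2\leq4\quad\Longrightarrow\quad(a_1,a_2,a_3)\in\Q\rho .
\end{equation}

Assume that some $R_j$ has degree at least $3$. Replacing $B$ by $\partial_xB$ if necessary, we have $R_j=a_ju^3+\cdots$ with $a\neq0$. The coefficient of $x$ in $B$ is $3\sum_ja_jq_j^2$ plus a polynomial of degree at most $3$, so $a\in\Q\rho$. By \eqref{E:q1}, $B(0,y)$ then has degree $7$, which is impossible.

Hence $R_j=a_ju^2+\cdots$, and \eqref{E:rho} applied to $B(0,y)$ gives $a\in\Q\rho$. Since
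$$\sum_j\rho_j(x+q_j)^2=-2xy-2y^3+y^2,$$
the polynomial $B$ has degree at most $3$. The five forms $(x+jy)^4$ are linearly independent, so every $Q_j$ has degree at most $3$ as well. This is a contradiction, and $w(P)=3$.

By part $(i)$, $c(P)\leq5$. Then $r\leq2$ in Lemma~\ref{L:minimal}, and \eqref{E:ratio} gives $c(P)\leq4$.
\end{proof}

\section{Families of nearly double complexity}\label{S:sharp}
We prove Theorem~D. A large power of $V_r$ has total degree almost twice its degree along any direction ${\bf 1}_S$, and we build an $r$-fold relation out of its derivatives. As in the example above, we start from an arithmetic progression. We then cancel its contribution using further polynomials, chosen so that they cannot do the same in a $1$-fold relation.

\subsection{Some preparatory work}
Fix an odd $r\geq3$. Let $R=\Q[t_1,\ldots,t_r]$ and $\fm=(t_1,\ldots,t_r)$, and put $t_S=\sum_{l\in S}t_l$ for $S\subset[r]$. If $q$ is a polynomial in a set of variables ${\bf y}$, take $r$ copies ${\bf y}_1,\ldots,{\bf y}_r$ of that set and write
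$$\ang q=\sum_{l=1}^rt_l\,q({\bf y}_l).$$
When $t_l$ acts as $\partial/\partial x_l$, Taylor's formula reads
\begin{equation}\label{E:taylor}
e^{\ang q}Q(x)=Q\big(x_1+q({\bf y}_1),\ldots,x_r+q({\bf y}_r)\big).
\end{equation}

For a single variable $y$, put $\pi(y)=(\ang y,\ang{y^2},\ldots)$. We substitute such sequences in polynomials in $z=(z_1,z_2,\ldots)$, and we give $z_a$ the \emph{weight} $a$. Let $\theta$ be one more variable. The word \emph{homogeneous} refers to the ordinary total degree in $t,z,\theta$. For $F\in R[z]$ and $\kappa\geq1$, let
$$\cD_\kappa F(z,\theta)=\text{the coefficient of $y^\kappa$ in }F(z_1+\theta y,z_2+\theta y^2,\ldots).$$
This operator lowers the weight by $\kappa$. If all monomials of $F$ have weight $\kappa$, then $\cD_\kappa F=F(\theta,\theta,\ldots)$.

\begin{lemma}\label{L:identity}
There are $L\in\N$, a nonzero homogeneous $\Delta\in R$, and a homogeneous $\Psi\in R[z]$ such that, with $\chi(\theta)=\prod_{S\subset[r]}(\theta-t_S)^L$, the following hold.

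\noindent $(i)$ $\Psi(\pi(y))=0$ and $\Psi(\theta,\theta,\ldots)=\Delta\chi(\theta)$.

\noindent $(ii)$ For every $b\geq1$, the remainder of $\Delta\theta^{b+L}$ on division by $\chi$ has its coefficients in the ideal generated by the $t_S^b$.
\end{lemma}

\begin{proof}
Work over the algebraic closure of $K=\Q(t_1,\ldots,t_r)$, and consider the map
$$\phi(y_1,\ldots,y_r)=(\ang y,\ldots,\ang{y^{r+1}}).$$
Suppose that $\phi(y)=(\theta,\ldots,\theta)$. The formal measure $\sum_lt_l\delta_{y_l}-\theta\delta_1$ has at most $r+1$ atoms, and its moments of orders $1,\ldots,r+1$ vanish. By Vandermonde's determinant it has no mass outside $0$. Hence $\theta=t_S$, where $S=\{l\colon y_l=1\}$. For $\theta=0$ the same argument gives $y=0$, because $t_S\neq0$ for nonempty $S$.

The components of $\phi$ are thus forms in $y$ with no common zero except the origin. So $\phi$ is a finite map and its image is closed. The ideal of the image is defined over $K$. Its restriction to the line $(\theta,\ldots,\theta)$ has no zeros other than the $t_S$, so it contains $\chi$ for some $L$. Clearing denominators and taking a homogeneous component gives $(i)$.

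By Hermite interpolation, the remainder of $\theta^{b+L}$ is
$$\sum_S\sum_{j<L}\binom{b+L}jt_S^{b+L-j}h_{S,j}(\theta).$$
Here the $h_{S,j}\in K[\theta]$ do not depend on $b$, and their denominators are products of differences $t_S-t_{S'}$. Multiplying $\Delta$ and $\Psi$ by a common denominator gives $(ii)$.
\end{proof}

Note that $\chi(0)=0$, because of the factor with $S=\emptyset$.

The next lemma uses a theorem of Sam and Snowden \cite[Section~8]{SS}. An \emph{$\mathrm{FS}^{\mathrm{op}}$-module} over $R$ is a sequence of $R$-modules $M_e$, $e\geq1$, together with maps $\sigma^*\colon M_n\to M_e$ that depend functorially on the surjections $\sigma\colon[e]\to[n]$. The theorem states that, over a Noetherian ring, every submodule of a finitely generated $\mathrm{FS}^{\mathrm{op}}$-module is finitely generated.

\begin{lemma}\label{L:noether}
There is an $m\in\N$ with the following property. For every $e\geq1$ there is a homogeneous $F_e\in R[z]$ of degree $e$, all of whose monomials have weight $e$ and degree at most $m$ in $z$, such that
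$$F_e\big(\ang y+\theta y_0,\ang{y^2}+\theta y_0^2,\ldots\big)\equiv(\ang y+\theta y_0)^e\pmod{\chi(\theta)}.$$
\end{lemma}

\begin{proof}
The graded ring $R'=R[\theta]/(\chi)$ is a finite $R$-module. Put $t_0=\theta$. Let $M_e$ be the free $R'$-module on the maps $f\colon[e]\to\{0,\ldots,r\}$, and let $\sigma^*[f]=[f\circ\sigma]$. This $\mathrm{FS}^{\mathrm{op}}$-module over $R$ is generated by $M_1,\ldots,M_{r+1}$, so it is finitely generated. The submodule generated by all the elements
$$\Pi_e=\sum_ft_{f(1)}\cdots t_{f(e)}[f]\in M_e$$
is therefore generated by $\Pi_1,\ldots,\Pi_m$ for some $m$. Thus
$$\Pi_e=\sum_{n\leq m}\ \sum_{\sigma\colon[e]\to[n]}\tau_\sigma\,\sigma^*\Pi_n,$$
and we can take $\tau_\sigma\in R$ homogeneous of degree $e-n$. Now send $[f]$ to $y_{f(1)}\cdots y_{f(e)}$. The image of $\sigma^*\Pi_n$ is $\prod_{l\leq n}(\ang{y^{a_l}}+\theta y_0^{a_l})$, where $a_l=|\sigma^{-1}(l)|$. So $F_e=\sum_\sigma\tau_\sigma\prod_lz_{|\sigma^{-1}(l)|}$ has the required properties.
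\end{proof}

For a monomial $v$, let $[v]$ denote the functional that extracts its coefficient. Given positive integers $\kappa_0,\ldots,\kappa_h$ with maximum $\kappa$, take variables $v_0,\ldots,v_h$ and $v_{e,i}$, $1\leq i\leq e\leq\kappa$, and put
\begin{equation}\label{E:lambda}
\lambda=\sum_{j=0}^h[v_j^{\kappa_j}]+\sum_{e=1}^\kappa\frac1{e!}[v_{e,1}\cdots v_{e,e}].
\end{equation}
Call a rational polynomial $q$ in these variables \emph{null} if $q(0)=0$ and $\lambda(q^e)=0$ for all $e\geq0$.

\begin{lemma}\label{L:null}
Let $\Phi$ be a rational polynomial in $h+1$ copies $z^{(0)},\ldots,z^{(h)}$ of $z$. Suppose that $\sum_j\cD^{(j)}_{\kappa_j}\Phi=0$, where $\cD^{(j)}$ acts on $z^{(j)}$. Then, modulo any given power of $\fm$, the polynomial $\Phi(\pi(v_0),\ldots,\pi(v_h))$ is a finite rational linear combination of series $e^{\ang q}$ with $q$ null.
\end{lemma}

\begin{proof}
Let $\psi=\sum_{j}\sum_{1\leq a\leq a_0}\psi_{j,a}v_j^a$ have indeterminate coefficients, with $a_0$ so large that $\Phi$ involves only the $z^{(j)}_a$ with $a\leq a_0$. Put $\phi_e=\lambda(\psi^e)$. Let $\cL$ be the linear functional on $\Q[\psi_{j,a}]$ determined by
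$$\cL(e^{\psi\cdot z})=\Phi(z),\qquad\text{where }\psi\cdot z=\sum_{j,a}\psi_{j,a}z^{(j)}_a.$$
The hypothesis says that $\cL\big(e^{\psi\cdot z}\sum_e\theta^e\phi_e/e!\big)=0$. So $\cL$ vanishes on the ideal generated by the $\phi_e$.

Take nonzero parameters $\zeta_{e,i}$, $1\leq i<e\leq\kappa$, and put
$$q=\psi+\sum_{e,i}\omega_{e,i}v_{e,i},\qquad\omega_{e,i}=\zeta_{e,i}\ \ (i<e),\qquad\omega_{e,e}=-\phi_e\prod_{i<e}\zeta_{e,i}^{-1}.$$
For $1\leq e\leq\kappa$ we have $\lambda(q^e)=\phi_e+\prod_i\omega_{e,i}=0$. For the other $e$ we have $\lambda(q^e)=0$ for degree reasons. So $q$ is null for all rational values of the parameters.

Modulo a power of $\fm$, the coefficients of $e^{\ang q}$ are finitely many Laurent polynomials in $(\psi,\zeta)$. Take their constant terms in $\zeta$, and then apply $\cL$. The constant term of a nonconstant monomial in the $\omega_{e,i}$ is either zero or, up to sign, a nonempty product of the $\phi_e$. So the result is $\cL(e^{\ang\psi})=\Phi(\pi(v_0),\ldots,\pi(v_h))$. To finish, note that every linear functional on a finite dimensional space of rational Laurent polynomials is a combination of evaluations at rational points.
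\end{proof}

\subsection{The construction}
For a large integer $\nu$, put
$$Q=V_r^\nu,\qquad d=\deg Q=\frac{\nu r(r+1)}2,\qquad s=\frac{\nu(r+1)^2}4+L.$$
Let $J\subset R$ be the ideal of differential operators that kill $Q$. Exactly $|S|(r+1-|S|)\leq(r+1)^2/4$ linear factors of $V_r$ are nonconstant in the direction ${\bf 1}_S$. So $J$ contains every $t_S^{s+1-L}$, and it also contains $\fm^{d+1}$. Both $d-s$ and $2s-d$ tend to infinity with $\nu$.

\begin{proposition}\label{P:tail}
There is a constant $C=C(r)$ with the following property. For all large $\nu$ there are a functional \eqref{E:lambda} with $\kappa_0=s+1$, a finite set $B$ of null polynomials, and elements $\tau_q\in\fm^{s+1-C}$ such that
$$\Delta\sum_{e>s}\frac{\ang{v_0}^e}{e!}\equiv\sum_{q\in B}\tau_q\,e^{\ang q}\pmod J.$$
\end{proposition}

\begin{proof}
Let $F=\sum_{e=s+1}^dF_e/e!$ and $G=\cD_{s+1}F$. Dividing by $\chi$, write
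$$G(z,\theta)=\chi(\theta)G_1(z,\theta)+G_2(z,\theta),\qquad\deg_\theta G_2<\deg\chi.$$
All monomials of $G$, $G_1$, $G_2$ have weight at most $d-s-1\leq s$. Since $G(z,0)=0$ and $\chi(0)=0$, we have $G_2(z,0)=0$.

By Lemma~\ref{L:noether}, $G(\pi(v_0),\theta)$ is congruent modulo $\chi$ to $\theta^{s+1}$ times a polynomial free of $\theta$. So Lemma~\ref{L:identity}$(ii)$ gives $\Delta G_2(\pi(v_0),\theta)\equiv0\pmod J$. Take a second copy $z'$ of $z$ and put
$$Y(z,z')=\Psi(z')G_1(z,z_1')+\Delta G_2(z,z_1').$$
By Lemma~\ref{L:identity}$(i)$,
\begin{equation}\label{E:Y}
Y(z;\theta,\theta,\ldots)=\Delta G(z,\theta),\qquad Y(\pi(v_0),\pi(v))\equiv0\pmod J,
\end{equation}
where $v$ is any new variable. In particular $Y(z,0)=0$. So $Y=Y_1+\cdots+Y_h$, where $Y_j$ has weight $j$ in $z'$. The congruence in \eqref{E:Y} holds for each $Y_j$ separately, because $Y_j$ gives the part of degree $j$ in the copies of $v$.

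Put $\kappa_0=s+1$ and $\kappa_j=j$ for $1\leq j\leq h$, and let
$$\Phi=\Delta F(z^{(0)})-\sum_{j=1}^hY_j(z^{(0)},z^{(j)}).$$
The operator $\cD^{(0)}_{s+1}$ kills every $Y_j$, since the weight of $Y_j$ in $z^{(0)}$ is at most $s$. Hence
$$\sum_{j=0}^h\cD^{(j)}_{\kappa_j}\Phi=\Delta G(z^{(0)},\theta)-\sum_{j=1}^hY_j(z^{(0)};\theta,\theta,\ldots)=0.$$
By \eqref{E:Y}, and by Lemma~\ref{L:noether} with $\theta=0$, we also have
$$\Phi(\pi(v_0),\ldots,\pi(v_h))\equiv\Delta\sum_{e>s}\frac{\ang{v_0}^e}{e!}\pmod J.$$

Both $\cD_{s+1}$ and division by $\chi$ respect homogeneity, so every monomial of $\Phi$ has total degree at least $s+1$. The degree of $\Phi$ in the $z$ variables is at most $C=m+\deg\Psi$. Therefore $\Phi=\sum_{|\beta|\geq s+1-C}t^\beta\Phi_\beta$, where the $\Phi_\beta$ have rational coefficients. The operators $\cD$ are $R$-linear, so Lemma~\ref{L:null} applies to each $\Phi_\beta$, modulo $\fm^{d+1}$. This completes the proof.
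\end{proof}

\begin{proof}[Proof of Theorem~D]
Take $\nu$ so large that Proposition~\ref{P:tail} applies and $d\leq2s+1-C$. We first build a family of polynomials in many variables.

For $0\leq j\leq s+1$ let $p_j=y+jy'$ and $\beta_j=(-1)^j\binom{s+1}j$. For $q\in B$, let $q^{(j)}$ be obtained from $q$ by substituting $p_j$ for $v_0$, and a $j$-th set of new variables for the remaining ones. Take one more new variable $\epsilon_{q,j}$ for each pair $(q,j)$. Our family $\mathcal P$ consists of the polynomials
$$p_j\quad\text{and}\quad q^{(j)}+i\epsilon_{q,j},\qquad 0\leq j\leq s+1,\quad q\in B,\quad1\leq i\leq s+1.$$
They are distinct and have zero constant term.

\emph{An $r$-fold relation of high degree.} For $e\leq s$ we have $\sum_j\beta_j\ang{p_j}^e=0$. Also $\tau_q(1-e^{\ang{\epsilon_{q,j}}})^{s+1}\equiv0\pmod J$, because $2s+2-C>d$. So Proposition~\ref{P:tail} gives
$$\sum_j\beta_j\Delta e^{\ang{p_j}}+\sum_j\sum_{q\in B}\sum_{i=1}^{s+1}\beta_j\beta_i\tau_q\,e^{\ang{q^{(j)}+i\epsilon_{q,j}}}\equiv0\pmod J.$$
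Apply this operator to $Q$. By \eqref{E:taylor} we get an $r$-fold relation of $\mathcal P$ whose entry at $p_j$ is $\beta_j\Delta(\partial)Q$.

We check that this entry is nonzero for large $\nu$, so that it has degree $d-\deg\Delta$. At a real point where $V_r\neq0$, the number $V_r^{-\nu}\Delta(\partial)V_r^\nu$ is a polynomial in $\nu$. Its coefficient of $\nu^{\deg\Delta}$ is $\Delta(\nabla\log|V_r|)$. The Hessian of $\log|V_r|$ is negative definite, since $V_r$ is a product of real linear forms that span the dual space. So the gradient has open image, and we can choose the point so that this coefficient is nonzero.

\emph{All $1$-fold relations have degree at most $s$.} Suppose that $\sum_{p\in\mathcal P}R_p(x+p)=0$. Set all variables except $x$ and one $\epsilon_{q,j}$ equal to zero. This gives a relation of $\{n,2n,\ldots,(s+1)n\}$. Hence $\deg R_p\leq s$ for $p=q^{(j)}+i\epsilon_{q,j}$.

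The $p_j^{s+1}$ are a basis of the forms of degree $s+1$ in $y,y'$. So there are combinations $\lambda_j'$ of the functionals $[y^ay'^{\,s+1-a}]$ with $\lambda_j'(p_{j'}^{s+1})=\delta_{jj'}$. Let $\lambda_j$ be the sum of $\lambda_j'$ and the copy of $\lambda-[v_0^{s+1}]$ in the $j$-th set of new variables. For any polynomial $\phi$ in the $v$ variables we then have $\lambda_j(\phi^{(j')})=\delta_{jj'}\lambda(\phi)$. Also, $\lambda_j$ kills all monomials that involve an $\epsilon$. As the elements of $B$ are null, $\lambda_j$ kills all powers of all members of $\mathcal P$ other than $p_j$. Applying it to the relation gives $R_{p_j}^{(s+1)}=0$.

\emph{Passing to one variable.} Substitute $n,n^K,n^{K^2},\ldots$ for the variables of $\mathcal P$. Choose $K$ so large that the substitution is injective on polynomials of degree at most $(s+1)\max_{p\in\mathcal P}\deg p$. The $r$-fold relation persists. A $1$-fold relation of degree greater than $s$ could be differentiated to one of degree exactly $s+1$. That one would lift to $\mathcal P$, which is impossible.

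Finally, clear denominators and subtract one member from all the others. We obtain a family $P$ of essentially distinct integer polynomials with
$$w(P)\leq s,\qquad c(P)\geq d-\deg\Delta .$$
As $\nu\to\infty$, the ratio $(d-\deg\Delta)/s$ tends to $2r/(r+1)$. Since $r$ can be taken arbitrarily large, the theorem follows.
\end{proof}

\end{document}
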